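\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\Hh}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Hydrodynamics without attractiveness: the disordered asymmetric
zero-range process with non-monotone rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider nearest-neighbour asymmetric zero-range processes on $\Z$ in which
every site has its own rate function and its own drift. The rates need not be
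monotone. We assume that the mean occupation of a site is a convex function of
the fugacity, which is the case for all nonincreasing rates. We prove a quenched
Euler hydrodynamic limit at all times, after shocks have formed, and at all
densities, including the condensed phase where the flux is constant.
Attractiveness is replaced by an exponential inequality for the current, which
is uniform in the environment, in the initial configuration and in time.
\end{abstract}

\section{Introduction}
The asymmetric zero-range process (AZRP) can condense for two reasons. In a
disordered medium, mass accumulates at the slowest sites \cite{ev96,kf}. If the
jump rate decreases with the occupation number, large piles are stable even in a
homogeneous medium \cite{ev00}. The interplay between disorder and decreasing
rates has been studied at equilibrium in \cite{gcs,gl}. In this paper we derive
the hydrodynamic equation when both effects are present.

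On the Euler scale one expects the entropy solution of
\begin{equation}\label{law}
\partial_t\rho+\partial_x[f(\rho)]=0,
\end{equation}
with a flux $f$ that is constant above the critical density $\rho_c$. For
nondecreasing rates, \eqref{law} was derived in \cite{rez} without disorder, and
in \cite{bfl} with disorder but without phase transition. The plateau was
obtained in \cite{sk} for $M/M/1$ queues in series, and by Bahadoran, Mountford,
Ravishankar and Saada \cite{bmrs} for bounded nondecreasing rates and
nearest-neighbour jumps. For decreasing rates it was predicted by Sch\"utz and
Harris \cite{sh}; this is recorded as an open problem in \cite{bmrs}.

The proofs just mentioned use attractiveness, which is lost as soon as the rates
fail to be nondecreasing. The relative entropy method \cite{yau} does not need
it, but applies only while the solution is smooth. Compensated compactness goes
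beyond shocks when the dynamics is supplemented with a diverging microscopic
viscosity \cite{ft}. For non-attractive systems with a drift, convergence at all
times is described as open in general in \cite[Section 6.3]{set}. In our setting
there are two further obstacles. A positive fraction of the mass may sit on a
vanishing fraction of the sites, and the environment need not be ergodic.

We prove \eqref{law} without monotonicity and without modifying the dynamics,
under the conditions of \cite{bmrs} on the environment. The disorder may affect
the speed of a site, its whole rate function, and the drift. The price is a
convexity condition on the rates, which makes $f$ concave. The main step is a
comparison inequality (Theorem \ref{th_comp}): a height function that starts
above an equilibrium profile stays above that profile, moved at almost the
equilibrium speed. We obtain it from a Lyapunov functional, the relative entropy
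of each site given everything to its right, weighted by an exponential of the
height. No two-block estimate is needed.

Section \ref{sec_results} contains the model and the results, and Section
\ref{sec_ex} gives examples and discusses the hypotheses. The proofs are in
Section \ref{sec_proof}, except for two lemmas about a single site, which are
proved in Appendices \ref{app_A} and \ref{app_B}.

\section{Notation and results}\label{sec_results}
We write $\N=\{0,1,\ldots\}$, and $\overline\N=\N\cup\{\infty\}$ for its
one-point compactification. Configurations are elements $\eta$ of $\N^\Z$, and
$\eta^{x,y}$ is obtained from $\eta$ by moving a particle from $x$ to $y$. The
integral of $F$ with respect to $\nu$ is denoted by $\nu(F)$.

\subsection{The process and its invariant measures}
Fix $A\ge1$ and a sequence $\omega(M)$ decreasing to $0$. We consider rate
functions $g:\overline\N\to[0,A]$ such that
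\begin{equation}\label{rates}
g(0)=0,\qquad g(j)\ge 1/A\ \ (j\ge1),\qquad
|g(j)-g(\infty)|\le\omega(M)\ \ (j\ge M\ge 1).
\end{equation}
For $0\le\varphi<g(\infty)$, define a probability measure on $\N$ and its mean by
\[
\theta_{g,\varphi}(j)=\frac1{Z_g(\varphi)}\frac{\varphi^j}{g(1)\cdots g(j)},
\qquad R_g(\varphi)=\sum_j j\,\theta_{g,\varphi}(j).
\]
Let $\G$ be the set of functions $g$ that satisfy \eqref{rates} and
\begin{equation}\label{convex}
R_g\text{ is convex on }[0,g(\infty)).
\end{equation}
This set is compact for the uniform norm.

An \emph{environment} consists of two sequences $(g_x)\in\G^\Z$ and
$(b_x)\in[0,A]^\Z$. The process $(\eta_t)_{t\ge0}$ has generator
\begin{equation}\label{gen}
\begin{split}
LF(\eta)=\sum_{x\in\Z}\Big\{&(1+b_x)\,g_x(\eta(x))\big[F(\eta^{x,x+1})-F(\eta)\big]\\
&+b_x\,g_{x+1}(\eta(x+1))\big[F(\eta^{x+1,x})-F(\eta)\big]\Big\}.
\end{split}
\end{equation}
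The rates are bounded, so the process is well defined from any configuration.
Subsection \ref{sub_env} shows how to put the usual models in this form. We set
\[
R_x=R_{g_x},\qquad\alpha(x)=g_x(\infty),\qquad c=\inf_x\alpha(x),\qquad
\G_c=\{g\in\G:g(\infty)\ge c\}.
\]
For $\varphi<c$, the measure $\mu_\varphi=\bigotimes_x\theta_{g_x,\varphi}$ is
invariant, and its mean current is $\varphi$.

A \emph{height function} of the process is a family of integers $h_x(t)$ such
that $h_{x-1}(t)-h_x(t)=\eta_t(x)$ and $h_x(t)-h_x(0)$ is the net number of
jumps from $x$ to $x+1$ up to time $t$.

\subsection{The effective flux}
The following two conditions are those of \cite{bmrs}, with the first one stated
for whole rate functions.

\begin{assumption}\label{as_av}
As $n\to\infty$, the measures $n^{-1}\sum_{x=1}^n\delta_{g_x}$ and
$n^{-1}\sum_{x=1}^n\delta_{g_{-x}}$ converge weakly to the same probability
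measure $Q_0$ on $\G$.
\end{assumption}

\begin{assumption}\label{as_def}
There is an increasing sequence of sites $(x_n)_{n\in\Z}$ such that
$\alpha(x_n)\to c$ and $x_{n+1}/x_n\to1$ as $n\to\pm\infty$.
\end{assumption}

The sites $x_n$ may have density zero. Both assumptions hold for almost every
realization of a stationary ergodic environment. Under Assumption \ref{as_av},
put
\[
\overline R(\varphi)=\int R_g(\varphi)\,Q_0(dg)\quad(0\le\varphi<c),\qquad
\rho_c=\overline R(c-)\in(0,\infty],
\]
and define the flux by
\begin{equation}\label{flux}
f(\rho)=\overline R^{\,-1}(\rho)\ \text{ if }\rho<\rho_c,\qquad
f(\rho)=c\ \text{ if }\rho\ge\rho_c .
\end{equation}
It is nondecreasing, concave and Lipschitz.

\subsection{The hydrodynamic limit}
A sequence of random configurations $(\eta^N)$ has \emph{profile} $\rho$ if
$N^{-1}\sum_x\eta^N(x)\delta_{x/N}$ converges vaguely, in probability, to
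$\rho(x)\,dx$.

\begin{theorem}\label{th_hydro}
Let the environment satisfy Assumption \ref{as_av}, and let $(\eta_0^N)$ have
profile $\rho_0\in L^\infty(\R)$. Suppose that Assumption \ref{as_def} holds, or
that $\rho_0\le\rho_c$. Then for every $t>0$ the sequence $(\eta^N_{Nt})$ has
profile $\rho(t,\cdot)$, where $\rho$ is the entropy solution of \eqref{law}
with flux \eqref{flux} and initial datum $\rho_0$.
\end{theorem}

No local equilibrium or entropy bound is required of the initial laws. The next
result is our substitute for attractiveness. It uses neither of the two
assumptions.

\begin{theorem}\label{th_comp}
Let $0<\eps<\varphi<c$ and $k^*<\infty$. There are constants $\Lambda$ and $C$,
depending only on $A,\omega,c,\varphi,\eps,k^*$, with the following property.
For every environment with $\inf\alpha\ge c$, every real sequence $(K_x)$ with
\[
R_x(\varphi)\le K_x-K_{x-1}\le k^*\qquad(x\in\Z),
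\]
every initial height function and every $t\ge0$,
\begin{equation}\label{comp}
\sum_{x\in\Z}\E\exp\Big(-\frac{h_x(t)+K_x-(\varphi-\eps)t}{\Lambda}\Big)
\le C\sum_{x\in\Z}\exp\Big(-\frac{h_x(0)+K_x}{\Lambda}\Big).
\end{equation}
\end{theorem}

\noindent\emph{Remarks on the proof.} The following formal computation is only
meant as a guide. Let $s$ be the relative entropy with respect to a density $k$,
and $q$ its flux, so that $\partial_ts+\partial_xq\le0$. Let $V$ satisfy
$\partial_xV=k-\rho$ and $\partial_tV=f(\rho)-f(k)$. For a positive decreasing
function $w$,
\[
\frac d{dt}\int s\,w(V)\,dx\le\int w'(V)\big[(f(\rho)-f(k))\,s-(\rho-k)\,q\big]dx ,
\]
and the bracket is nonnegative when $f$ is concave. This is the div--curl
pairing of the mass with one entropy \cite{tar}. That one entropy suffices for a
strictly convex flux is due to Panov \cite{pan}, and the proof in \cite{dow}
goes through the potential $V$. The role of the thermodynamic entropy in the
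selection of weak solutions is also central to the Jensen--Varadhan theory
\cite{var}.

We carry out this computation on the particle system itself. The entropy density
is replaced by a conditional relative entropy, in the spirit of the finite-box
free energies of \cite{hs}. Two further ideas are used. First, the conditional
jump rates form an approximate martingale in the space variable, and this yields
local equilibrium one site at a time, in any environment. Second, the weight
varies a lot across a condensate. We therefore censor the occupation number at a
geometric level, which charges each particle of a large pile with the weight of
its own height.

\section{Discussion and examples}\label{sec_ex}
\subsection{The convexity condition}
Condition \eqref{convex} says that the homogeneous process with rate $g$ has a
concave flux. It is preserved when $g$ is multiplied by a constant, and it holds
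if $g$ is nondecreasing and concave \cite{bs}. It also holds for all decreasing
rates.

\begin{lemma}
If $g$ satisfies \eqref{rates} and is nonincreasing on $\{1,2,\ldots\}$, then
$R_g$ is convex.
\end{lemma}

\begin{proof}
The Taylor coefficients of $Z_g$ form a log-convex sequence starting from $1$.
By Kaluza's theorem \cite{kal}, $P=1-1/Z_g$ has nonnegative coefficients. So do
$\log Z_g=\sum_{j\ge1}P^j/j$ and $R_g(\varphi)=\varphi(\log Z_g)'(\varphi)$.
\end{proof}

\subsection{Some environments}\label{sub_env}
\begin{example}[Site disorder]
Suppose that a particle leaves $x$ at rate $a(x)g(\eta(x))$, with $a$ bounded
above and away from $0$, and goes to the right with probability $p>1/2$. This is
\eqref{gen} with $g_x=(2p-1)a(x)g$ and $b_x=(1-p)/(2p-1)$. Theorem
\ref{th_hydro} gives the conclusion of \cite[Theorem 2.1]{bmrs}, with
monotonicity of $g$ replaced by \eqref{convex}.
\end{example}

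\begin{example}[Random interaction]
Take $g_x(j)=\alpha(x)(1+\beta(x)/j)$ for $j\ge1$, where $(\alpha(x),\beta(x))$
is stationary and ergodic with values in a compact subset of
$(0,\infty)\times[0,\infty)$. Theorem \ref{th_hydro} applies to almost every
environment and every bounded profile. For constant $\beta$, the conditions
under which $\rho_c<\infty$ are worked out in \cite{gl}. If $\alpha$ is constant
too and $\beta>2$, we obtain the equation predicted in \cite{sh}.
\end{example}

\begin{example}[Random drift]
Suppose that a particle leaves $x$ at rate $G_x(\eta(x))$ and goes to the right
with probability $p_x$, where $\inf_xp_x>1/2$. This is \eqref{gen} with
\[
b_{x-1}=\sum_{j\ge0}\prod_{i=0}^j\frac{1-p_{x+i}}{p_{x+i}},\qquad
g_x=\frac{p_xG_x}{1+b_x}.
\]
If $(p_x,G_x)$ is stationary and ergodic with $G_x\in\G$, the theorem applies
almost surely, after adjusting $A$ and $\omega$.
\end{example}

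\subsection{Scope of the hypotheses}
Theorem \ref{th_hydro} does not contain the theorem of \cite{bmrs}, which allows
nondecreasing rates with a non-concave flux, and speeds that are not bounded
below. We use \eqref{convex} in an essential way, since we have only one
entropy. We do not treat longer jumps, higher dimensions, or macroscopically
isolated defects.

\section{Proof of Theorem \ref{th_hydro}}\label{sec_proof}
After some preliminaries, we reduce Theorem \ref{th_hydro} to two bounds on the
current (Subsection \ref{sub_red}). The lower bound is deduced from Theorem
\ref{th_comp} in Subsection \ref{sub_low}. The upper bound is proved in
Subsection \ref{sub_up}. Subsection \ref{sub_comp}, which is the core of the
paper, proves Theorem \ref{th_comp}.

\subsection{Preliminary material}
\begin{lemma}\label{lem_prop}
There are constants $v_0$ and $C$, depending only on $A$, such that the
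following holds for $\ell\ge v_0t$. Two processes whose environments and initial
configurations agree on $[x-\ell,x+\ell]$ can be coupled so that, with
probability at least $1-Ce^{-\ell/2}$, they have the same jumps across $(x,x+1)$
up to time $t$. Either process may live on a larger interval or on a ring.
\end{lemma}

\begin{proof}
Drive both processes by the same Poisson clocks on the bonds, of rate
$C_0=A(1+2A)$, with uniform marks deciding which jump occurs, if any. A
discrepancy can reach $(x,x+1)$ only if $\ell-1$ consecutive clocks ring in
order on one side. Apply the exponential Markov inequality, with $v_0=4C_0$.
\end{proof}

For each $\iota>0$, the laws $\theta_{g,\varphi}$ with $g\in\G$ and
$\varphi\le g(\infty)-\iota$ have uniformly exponential tails. Hence
$R_g(\varphi)$ and $R_g'(\varphi)$ are jointly continuous on
$\{\varphi<g(\infty)\}$. Under Assumption \ref{as_av}, for $\varphi<c$ and
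locally uniformly in $y\le x$,
\begin{equation}\label{av}
\frac1N\sum_{Ny<z\le Nx}R_z(\varphi)\to(x-y)\overline R(\varphi),\qquad
\frac1N\sum_{Ny<z\le Nx}R_z'(\varphi)\to(x-y)\overline R'(\varphi).
\end{equation}
Let $\Phi_g$ be the inverse of $R_g$, extended by the value $g(\infty)$ to the
rest of $[0,\infty]$, and let $\Phi_x=\Phi_{g_x}$. The function $\Phi_g$ is
concave and nondecreasing, and it is $A$-Lipschitz because $\Phi_g'(0)=g(1)$.

For a probability measure $\nu$ on $\overline\N$, we measure the distance to
equilibrium by
\[
e(\nu)=\sum_{j\in\N}\big|g(j+1)\nu(j+1)-\nu(g)\,\nu(j)\big| .
\]

\begin{lemma}\label{lem_zero}
Let $e(\nu)=0$ and $\lambda=\nu(g)$. Then $\lambda\le g(\infty)$, and
$\nu=\theta_{g,\lambda}$ if $\lambda<g(\infty)$. In all cases $\nu$
stochastically dominates $\theta_{g,\psi}$ for every $\psi<\lambda$.
\end{lemma}

\begin{proof}
If $\nu(\N)=0$, then $\lambda=g(\infty)$ and there is nothing to prove.
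Otherwise $\nu(j)$ is proportional to $\lambda^j/(g(1)\cdots g(j))$ on $\N$.
Summability gives $\lambda\le g(\infty)$, and
$\nu=(1-\beta)\theta_{g,\lambda}+\beta\delta_\infty$ for some $\beta$. Thus
$\lambda=(1-\beta)\lambda+\beta g(\infty)$, so that $\beta=0$ if
$\lambda<g(\infty)$. Finally, $\theta_{g,\psi}$ increases stochastically with
$\psi$.
\end{proof}

\subsection{Reduction to the current}\label{sub_red}
By passing to subsequences and conditioning, we may assume that the
configurations $\eta_0^N$ are deterministic. Normalize the heights by
$h_0(0)=0$, and set $H^N(t,x)=N^{-1}h_{\lfloor Nx\rfloor}(Nt)$. Then
$H^N(0,x)\to H_0(x):=-\int_0^x\rho_0$ locally uniformly. For $v\ge0$ let
\[
f^*(v)=\sup_{\rho\ge0}\{f(\rho)-v\rho\}
=\sup_{0\le\varphi<c}\{\varphi-v\overline R(\varphi)\},
\]
which is continuous on $[0,\infty)$, and define
\begin{equation}\label{hl}
H(t,x)=\inf_{y\le x}\Big\{H_0(y)+tf^*\Big(\frac{x-y}t\Big)\Big\}.
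\end{equation}
We use the following classical facts about this Hopf--Lax formula (see
\cite[Chapter 3]{lce}, and \cite{sk} for a flux with a plateau). The function
$H$ is Lipschitz, $0\le-\partial_xH\le\|\rho_0\|_\infty$, and
$\partial_tH=f(-\partial_xH)$ almost everywhere. Moreover
$\rho=-\partial_xH$ is the entropy solution of \eqref{law}.

\begin{proposition}\label{prop_low}
Under Assumption \ref{as_av}, $[H^N(t,x)-H(t,x)]^-\to0$ in probability for all
$t>0$ and $x\in\R$.
\end{proposition}

\begin{proposition}\label{prop_up}
Under the hypotheses of Theorem \ref{th_hydro},
$\limsup_N\E H^N(t,x)\le H(t,x)$ for all $t>0$ and $x\in\R$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th_hydro}]
The number of jumps across a bond is dominated by a Poisson process, so the
variables $H^N(t,x)$ are uniformly integrable. The two propositions therefore
give $H^N(t,x)\to H(t,x)$ in $L^1$. The rescaled mass of $(y,x]$ at time $Nt$ is
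$H^N(t,y)-H^N(t,x)$, and it converges to $\int_y^x\rho(t,\cdot)$.
\end{proof}

\subsection{The lower bound}\label{sub_low}
\begin{lemma}\label{lem_plane}
Let $0<\eps<\varphi<c$, $k\ge\overline R(\varphi)$, $\sigma>0$ and $x,m\in\R$.
Uniformly over initial heights such that $h_z(0)\ge Nm-k(z-Nx)$ for
$|z-Nx|\le2v_0\sigma N$,
\[
\Prob\big(H^N(\sigma,x)\le m+(\varphi-2\eps)\sigma\big)\to0 .
\]
\end{lemma}

\begin{proof}
Take $K_{\lfloor Nx\rfloor}=0$ and
$K_z-K_{z-1}=R_z(\varphi)+k-\overline R(\varphi)$. These increments lie between
a positive constant and some $k^*$. By \eqref{av}, $h_z(0)+K_z\ge Nm-o(N)$ in
the given window. By Lemma \ref{lem_prop} we may change the configuration
outside the window. We empty the sites to its right, and put
$\lceil k^*\rceil+1$ particles on each site to its left. Then $h_z(0)+K_z$ grows
linearly away from the window, and the right side of \eqref{comp} is at most
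$e^{-(Nm-o(N))/\Lambda}$. Keep the term with index $\lfloor Nx\rfloor$ on the
left side, and apply Markov's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_low}]
Let $G$ be a mollification of $H$ at scale $\iota$, with a kernel that only
involves later times. Then $|G-H|\le C\iota$, the second derivatives of $G$ are
bounded by $C/\iota$, and $\partial_tG\le f(-\partial_xG)$ by concavity of $f$.
Fix $\kappa\in(0,c/2)$ and a time step $\sigma$ dividing $t$. We prove by
induction on $j$ that for every $x$, with probability tending to $1$,
\begin{equation}\label{ind}
H^N(j\sigma,x)\ge G(j\sigma,x)-\gamma_j,\qquad
\gamma_j=C'\iota+C'j(\kappa\sigma+\sigma^2/\iota),
\end{equation}
where $C'$ does not depend on $\iota,\kappa,\sigma$. This is clear for $j=0$.

Assume \eqref{ind} at time $s=j\sigma$. Since $H^N(s,\cdot)$ is monotone and $G$
is continuous, the bound holds simultaneously for all points of a bounded
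interval, with an extra error $\kappa\sigma$. Fix $x$, and set
\[
k_0=-\partial_xG(s,x),\qquad\varphi=\max(f(k_0)-\kappa,\kappa),\qquad
k=\max(k_0,\overline R(\varphi)).
\]
Then $0\le k-k_0\le\overline R(\kappa)\le C\kappa$. By Taylor's formula, with
probability tending to $1$ the heights at time $Ns$ satisfy the hypothesis of
Lemma \ref{lem_plane} with $m=G(s,x)-\gamma_j-C(\kappa\sigma+\sigma^2/\iota)$.
The Markov property and that lemma, with $\eps=\kappa/2$, give
$H^N(s+\sigma,x)\ge m+(f(k_0)-2\kappa)\sigma$ with probability tending to $1$.
Since $G(s+\sigma,x)\le G(s,x)+\sigma f(k_0)+C\sigma^2/\iota$, we obtain
\eqref{ind} for $j+1$.

At time $t$ the error is $C'(\iota+\kappa t+\sigma t/\iota)$. Let $\sigma$,
$\kappa$ and then $\iota$ tend to $0$.
\end{proof}

\subsection{The upper bound}\label{sub_up}
Here we work on a ring, and use the entropy production bound of \cite{gpv}. Let
$\mathbf 1_z$ be the configuration with a single particle, at $z$. For a law $P$
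on configurations, put
\[
\mathfrak D_z(P)=\sum_\xi\Big(\sqrt{P(\xi+\mathbf 1_z)g_z(\xi(z)+1)}
-\sqrt{P(\xi+\mathbf 1_{z+1})g_{z+1}(\xi(z+1)+1)}\Big)^2 .
\]
This is a convex function of $P$. By the Cauchy--Schwarz inequality, for bounded
$F$,
\begin{equation}\label{exch}
\big|E_P[g_z(\eta(z))F(\eta-\mathbf 1_z)]
-E_P[g_{z+1}(\eta(z+1))F(\eta-\mathbf 1_{z+1})]\big|
\le2\|F\|_\infty\sqrt{A\,\mathfrak D_z(P)}.
\end{equation}
The next lemma is proved in Appendix \ref{app_A}.

\begin{lemma}\label{lem_one}
For every $\kappa>0$ there are $\ell\ge1$ and $d_0>0$ such that, for any
environment on a ring with more than $\ell$ sites, any law $P$ and any site $y$,
\[
\max_{y\le z<y+\ell}\mathfrak D_z(P)\le d_0\quad\Longrightarrow\quad
E_P[g_y(\eta(y))]\le\Phi_y\big(E_P[\eta(y)]\big)+\kappa .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop_up}]
Fix $t,x$ and $y<x$. By Lemma \ref{lem_prop}, we may close the interval
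$[-BN,BN]$ into a ring, for a large constant $B$. Let $P_s$ be the law of the
resulting process, and $\overline H=\limsup_N\E H^N$ its upper mean height. The
measure $\mu_{c/2}$ is invariant on the ring. There are $O(N)$ sites and
particles, so the entropy of $P_0$ relative to $\mu_{c/2}$ is $O(N)$. Its time
derivative is at most $-\sum_z\mathfrak D_z(P_s)$. Hence
\begin{equation}\label{dir}
\int_0^\infty\sum_z\mathfrak D_z(P_s)\,ds\le CN .
\end{equation}

\emph{Step one: the mean height is a subsolution.} Fix $\sigma,\kappa>0$ and let
\[
U_z(s)=\frac1{\sigma N}\int_s^{s+\sigma N}\E h_z(s')\,ds' .
\]
Then $|U_z-\E h_z|\le C\sigma N$, $|\dot U_z|\le C$ and
$|\ddot U_z|\le C/(\sigma N)$. Take $\ell,d_0$ from Lemma \ref{lem_one}, with
$2A\sqrt{Ad_0}\le\kappa$. Call $z$ \emph{good} if
$\int_0^\infty\mathfrak D_{z'}(P_s)\,ds\le d_0\sigma N$ for $z\le z'<z+\ell$. By
\eqref{dir}, the number of other sites is bounded uniformly in $N$. The drift of
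$h_z$ is $g_z(\eta(z))+b_z[g_z(\eta(z))-g_{z+1}(\eta(z+1))]$. Apply Lemma
\ref{lem_one}, and \eqref{exch} with $F=1$, to the average of $P_{s'}$ over
$s'\in[s,s+\sigma N]$. For good $z$ and all $s$, this gives
\begin{equation}\label{sub}
\dot U_z(s)\le\Phi_z\big(U_{z-1}(s)-U_z(s)\big)+2\kappa .
\end{equation}

\emph{Step two: along characteristics.} Let $0\le\varphi<c$ and
$\tau_z=R_z'(\varphi)$; these numbers are bounded. By concavity,
$\tau_z\Phi_z(\rho)\le\tau_z\varphi+\rho-R_z(\varphi)$ for all $\rho$. For good
$z$, Taylor's formula and \eqref{sub} give
\[
U_z(s+\tau_z)\le U_{z-1}(s)+\tau_z(\varphi+2\kappa)-R_z(\varphi)+O(1/N).
\]
For the other sites the same holds with error $O(1)$, because $U_z\le U_{z-1}$.
Sum over $z$, use \eqref{av}, and let $\kappa,\sigma\to0$. For $y\le y'<x$ and
$s\ge0$ we get
\begin{equation}\label{char}
\overline H\big(s+(x-y')\overline R'(\varphi),x\big)\le\overline H(s,y')
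+(x-y')\big[\varphi\overline R'(\varphi)-\overline R(\varphi)\big].
\end{equation}

\emph{Step three: at defects.} Suppose that Assumption \ref{as_def} holds. For
each $\iota>0$, the number of sites $z\in[(y-\iota)N,yN]$ with
$\alpha(z)\le c+\kappa$ tends to infinity, so one of them is good. At that site
\eqref{sub} gives $\dot U_z\le c+3\kappa$, and $h_{\lfloor Ny\rfloor}\le h_z$.
Letting $\iota,\kappa,\sigma\to0$,
\begin{equation}\label{cap}
\overline H(s,y)\le H_0(y)+cs .
\end{equation}

\emph{Step four: conclusion.} Let $v=(x-y)/t$ and $v_c=1/\overline R'(c-)$. We
claim that
\begin{equation}\label{claim}
\overline H(t,x)\le H_0(y)+tf^*(v).
\end{equation}
If $v\overline R'(0)\ge1$, use \eqref{char} with $s=\varphi=0$ and
$(x-y')\overline R'(0)=t$, together with $H_0(y')\le H_0(y)$ and $f^*\ge0$. If
$v\overline R'(\varphi)=1$ for some $\varphi<c$, use \eqref{char} with $s=0$ and
$y'=y$. These two cases cover all $v>v_c$. If $v\le v_c$ and Assumption
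\ref{as_def} holds, use \eqref{char} and \eqref{cap} with $y'=y$ and
$s=t(1-v\overline R'(\varphi))$. They give
\[
\overline H(t,x)\le H_0(y)+t\,[\varphi-v\overline R(\varphi)]+(c-\varphi)t,
\]
and \eqref{claim} follows as $\varphi\uparrow c$.

By continuity, the infimum in \eqref{hl} can be taken over $y<x$, which ends the
proof under Assumption \ref{as_def}. If instead $\rho_0\le\rho_c$, it can be
taken over $y<x-v_ct$. Indeed, when $v_c>0$ we have $f^*(v)=c-v\rho_c$ for
$v\le v_c$, so the expression in \eqref{hl} is nondecreasing in $y$ on
$[x-v_ct,x]$. Thus the cases $v>v_c$ are enough.
\end{proof}

\subsection{Proof of Theorem \ref{th_comp}}\label{sub_comp}
Fix $0<\eps<\varphi/2$ and put $\varphi'=\varphi-\eps$. We shall prove
\eqref{comp} with $2\eps$ in place of $\eps$. We choose, in this order, a number
$\eps_0>0$, a large integer $M$, and a small $\delta\in(0,1/2]$, and we write
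$a=1-\delta$. Constants $C$ depend only on $A,\omega,c,\varphi,\eps,k^*$.
Constants $C_M$ may also depend on $M$, but not on $\delta$.

\subsubsection{Censored entropies}
Let $g\in\G_c$, $\alpha=g(\infty)$ and $\theta=\theta_{g,\varphi}$. Write
$\bar\nu(m)=\nu([m,\infty])$. Since $\theta(j+1)/\theta(j)=\varphi/g(j+1)$ and
$\varphi<c$,
\begin{equation}\label{geo}
\bar\theta(j)\le C\theta(j),\qquad
C^{-1}\le\bar\theta(j+1)/\theta(j)\le C,\qquad\theta(j)\ge e^{-C(j+1)} .
\end{equation}
For $m\ge1$, divide $\overline\N$ into the cells $\{0\},\ldots,\{m-1\}$ and
$[m,\infty]$. Let $[j]_m$ be the cell that contains $j$, and let
$\Hh_m(\nu|\nu')$ be the relative entropy of the restrictions of $\nu,\nu'$ to
this partition. It is nondecreasing in $m$. Define
\begin{gather*}
i_m(\nu;j)=\log\frac{\nu([j]_m)}{\theta([j]_m)},\qquad
I(\nu;j)=\sum_{m>M}\delta a^{m-M-1}\,i_m(\nu;j),\qquad S(\nu)=\Hh_M(\nu|\theta),\\
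u(j)=a^{(j-M)^+},\qquad\zeta(j)=\min(j,M-1),\qquad
q(\lambda)=\lambda\log(\lambda/\varphi)-\lambda+\varphi .
\end{gather*}

We need two formulas. First, use the chain rule for entropy, and bound the
relative entropy on $[M,\infty]$ by the mean of $-\log\theta(\cdot\,|[M,\infty])$.
By \eqref{geo}, for $m>M$,
\begin{equation}\label{tail}
\Hh_m(\nu|\theta)\le S(\nu)+C\bar\nu(M)
+\big(\log(\alpha/\varphi)+A\omega(M)\big)\sum_j\nu(j)\,(j\wedge m-M)^+ .
\end{equation}
Second, let $\nu$ be a law on $\N$ with $\lambda=\nu(g)>0$, and let
$\hat\nu(j)=g(j+1)\nu(j+1)/\lambda$. Then $e(\nu)=\lambda\|\hat\nu-\nu\|_1$ and
$\hat\theta=\theta$. If $\hat\nu(j)>0$, we have
$i_{m+1}(\nu;j+1)=\log(\lambda/\varphi)+i_m(\hat\nu;j)$ exactly for $j<m$, and
up to $C\omega(m)$ for $j\ge m$. Averaging with the weights $\delta a^{m-M}$,
$m\ge M$, gives
\begin{equation}\label{shift}
\big|I(\nu;j+1)-\log(\lambda/\varphi)-\delta\,i_M(\hat\nu;j)-aI(\hat\nu;j)\big|
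\le C\omega(M)\,(1-u(j+1)).
\end{equation}

Condition \eqref{convex} enters only through the next lemma, proved in Appendix
\ref{app_B}.

\begin{lemma}\label{lem_T}
There are $\eps_0,\kappa_0>0$ with the following property. Given $C_1$, for all
large $M$ there is $C_M$ such that, for all $g\in\G_c$, $k\ge R_g(\varphi)$ and
all laws $\nu$ on $\overline\N$, with $\lambda=\nu(g)$,
\[
T(\nu):=(\nu(\zeta)-k)\,q(\lambda)-(\lambda-\varphi')(S(\nu)+\eps_0)
\le-\kappa_0-C_1\bar\nu(M)+C_M\,e(\nu).
\]
\end{lemma}

\subsubsection{The functional}
Consider first the process on the sites $1,\ldots,n$ with closed boundaries. Its
state is a nonincreasing sequence $(h_0,\ldots,h_n)$ in which $h_0$ and $h_n$ are
fixed. Assume that the initial law charges every such state. The same is then
true at all times. Below, $\E$ is the expectation at a fixed time $t$, and sums
over $x$ run from $2$ to $n-1$. Symbols such as $I,S,e,T$, when applied at site
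$x$, are defined with $g=g_x$ and $k=k_x:=K_x-K_{x-1}$.

Let $\F_x=\sigma(h_y:y\ge x)$. For $x\ge2$, let $\nu_x$ be the law of $\eta(x)$
given $\F_x$. Its support is $\{0,\ldots,h_0-h_x\}$. Put
\[
\lambda_x=\E[g_x(\eta(x))\,|\,\F_x],\qquad
r_x=\frac{g_x(\eta(x)+1)\,\nu_x(\eta(x)+1)}{\nu_x(\eta(x))},\qquad
J_x=(1+b_x)\lambda_x-b_xr_{x+1}.
\]
Both $\lambda_x$ and $r_{x+1}$ are $\F_x$-measurable, and each vanishes exactly
when $h_x=h_0$. On that event, any term having one of them as a factor is taken
to be $0$. Conditioning on $\F_{x+1}$ gives, for every function $F$,
\begin{equation}\label{cv}
\E\big[g_{x+1}(\eta(x+1))F(h_x-1,h_{x+1},\ldots)\big]
=\E\big[r_{x+1}F(h_x,h_{x+1},\ldots)\big].
\end{equation}
We also have $\E[r_x|\F_x]=\lambda_x$ and $e(\nu_x)=\E[\,|r_x-\lambda_x|\,|\F_x]$.

Introduce the weights
\[
w_x=a^{h_x+K_x}e^{\delta\varphi't},\qquad W_x=w_x\,u(\eta(x)+1),\qquad
z_x=\E[1-u(\eta(x)+1)\,|\,\F_x].
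\]
Then $w_x$ is $\F_x$-measurable, $\nu_x(1-u)\le z_x\le\nu_x(1-u)+\delta\bar\nu_x(M)$,
and
\begin{equation}\label{ratio}
w_{x-1}=w_x\,a^{\eta(x)-k_x}=W_x\,a^{\zeta(\eta(x))-k_x}.
\end{equation}
Our Lyapunov functional is
\[
\mathcal Z(t)=\sum_x\E Y_x,\qquad Y_x=w_x\big(I(\nu_x;\eta(x))+\eps_0\big).
\]
Let $\mathcal W=\sum_x\E w_x$ and $\mathcal B=\E(w_1+w_{n-1})$. By \eqref{geo},
$0\le\Hh_m(\nu_x|\theta)\le Cm$, so
\begin{equation}\label{equiv}
\eps_0\mathcal W\le\mathcal Z\le C(M+1/\delta)\,\mathcal W .
\end{equation}

\begin{proposition}\label{prop_lyap}
One can choose $M$, and then any small enough $\delta$, so that
$d\mathcal Z/dt\le C_M\mathcal B$ for all $n$ and $t$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th_comp}]
We may assume that the right side of \eqref{comp} is finite. Since the rates are
bounded, $\E w_x(t)\le e^{Ct}\,\E w_x(0)$. Proposition \ref{prop_lyap} and
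\eqref{equiv} give
\[
\eps_0\mathcal W(t)\le C(M+1/\delta)\,\mathcal W(0)+C_Me^{Ct}\mathcal B(0).
\]
This inequality is linear in the initial law, so it extends to deterministic
initial states. Apply it to the restrictions of $h(0)$ to intervals increasing
to $\Z$. Then $\mathcal B(0)\to0$ by summability, and Lemma \ref{lem_prop} and
Fatou's lemma give the bound in infinite volume. Finally take
$\Lambda=-1/\log a$, and $\delta$ so small that
$\delta\Lambda\varphi'\ge\varphi-2\eps$.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop_lyap}}
\emph{Step one: the derivative of one term.} We have
$\frac d{dt}\E Y_x=\E[\partial_tY_x+LY_x]$, and we examine the contributions in
turn. Bonds $(y,y+1)$ with $y\le x-2$ do not affect $Y_x$.

\smallskip
(a) \emph{Bonds $(y,y+1)$ with $y>x$.} Their rates are $\F_x$-measurable. Their
jumps leave $w_x$ and $\eta(x)$ unchanged, and replace $\nu_x$ by another law
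$\tilde\nu$. Given $\F_x$, the mean change of $i_m$ is
$-\Hh_m(\nu_x|\tilde\nu)$. So these bonds contribute at most $0$.

\smallskip
(b) \emph{Explicit dependence on time.} The derivative of $i_m(\nu_x;\eta(x))$
has conditional mean zero, and $\partial_tw_x=\delta\varphi'w_x$. Use
\eqref{tail} and the identity
$\delta\sum_{m>M}\delta a^{m-M-1}(j\wedge m-M)^+=1-u(j)$. We find that
$\E\,\partial_tY_x$ is at most
\begin{equation}\label{cb}
\E\,w_x\Big[\delta\varphi'(S(\nu_x)+\eps_0)
+\Big(\varphi\log\frac{\alpha(x)}\varphi+C\omega(M)\Big)z_x
+C\delta\,\bar\nu_x(M)\Big].
\end{equation}

(c) \emph{The bond $(x,x+1)$.} Let $\nu_x^+$ be $\nu_x$ evaluated at
$(h_x+1,h_{x+1},\ldots)$. It has the same support as $\hat\nu_x$. A jump to the
right from $\eta(x)=j+1$ changes $Y_x$ by $w_x\Delta(j)$, where
\[
\Delta(j)=a\big(I(\nu_x^+;j)+\eps_0\big)-\big(I(\nu_x;j+1)+\eps_0\big).
\]
Jumps to the right thus contribute $(1+b_x)\E[w_x\lambda_x\hat\nu_x(\Delta)]$.
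Jumps to the left are the reverse transitions, and by \eqref{cv} they contribute
$-b_x\E[w_xr_{x+1}\nu_x^+(\Delta)]$. By \eqref{shift}, up to an error
$C\omega(M)(1-u(j+1))$,
\[
\Delta(j)=-\log(\lambda_x/\varphi)-\delta\big(i_M(\hat\nu_x;j)+\eps_0\big)
+a\big(I(\nu_x^+;j)-I(\hat\nu_x;j)\big).
\]
The last bracket has $\hat\nu_x$-mean at most $-\Hh_M(\hat\nu_x|\nu_x^+)$, and
its $\nu_x^+$-mean is nonnegative. The $\nu_x^+$-mean of $i_M(\hat\nu_x;\cdot)$
is $S(\nu_x^+)-\Hh_M(\nu_x^+|\hat\nu_x)\le S(\nu_x^+)$. The errors add up to at
most $C\omega(M)\E[w_xz_x]$; for jumps to the left, apply \eqref{cv} backwards
to see this. The contribution of this bond is therefore at most
\begin{equation}\label{cc}
\E\,w_x\Big[-J_x\log\frac{\lambda_x}\varphi
-a\lambda_x\Hh_M(\hat\nu_x|\nu_x^+)+\delta\,\Sigma_x+C\omega(M)z_x\Big],
\end{equation}
where
\[
\Sigma_x=-(1+b_x)\lambda_x\big(S(\hat\nu_x)+\eps_0\big)
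+b_xr_{x+1}\big(S(\nu_x^+)+\eps_0\big).
\]

(d) \emph{The bond $(x-1,x)$.} Its jumps change $\eta(x)$ but not $w_x$ or
$\nu_x$. By \eqref{cv} it contributes
$\E\,w_xJ_{x-1}[I(\nu_x;j+1)-I(\nu_x;j)]$, with $j=\eta(x)$. Treating separately
the levels $m>j+1$ and $m=j+1$, we get
\[
I(\nu_x;j+1)-I(\nu_x;j)=u(j+1)\log\frac{r_x}\varphi
+\mathbf 1_{\{j\ge M\}}\,\delta a^{j-M}\Big(\log\tau
-\log\frac{\bar\theta(j+1)}{\theta(j)}\Big),
\]
where $\tau=\bar\nu_x(j+1)/\nu_x(j)$. We have $\lambda_{x-1}\le A$ and
$r_x\le A\tau$. By \eqref{geo}, the product of $J_{x-1}$ with the last bracket
is at most
\[
C\big(1+\log^+\tau+\tau\log^+(C/\tau)\big)\le\tfrac14c_1\tau+C,\qquad
c_1:=c-\varphi-\varphi\log(c/\varphi)>0 .
\]
Moreover $\sum_{j\ge M}\delta a^{j-M}\bar\nu_x(j+1)=\nu_x(1-u)\le z_x$. The
contribution of this bond is therefore at most
\begin{equation}\label{cd}
\E\Big[W_xJ_{x-1}\log\frac{r_x}\varphi\Big]
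+\E\,w_x\big[\tfrac14c_1z_x+C\delta\,\bar\nu_x(M)\big].
\end{equation}

\medskip
\emph{Step two: summation.} We pair the logarithmic term of \eqref{cd} with that
of \eqref{cc} at site $x-1$. Write $\lambda,r,b$ for
$\lambda_{x-1},r_x,b_{x-1}$, and define
\[
\mathcal D_x=\Big[\lambda\log\frac\lambda r-\lambda+r\Big]
+b(\lambda-r)\log\frac\lambda r\ \ge\ (\sqrt\lambda-\sqrt r)^2 .
\]
Since $J_{x-1}=\lambda+b(\lambda-r)$, we have the identity
\begin{equation}\label{pair}
J_{x-1}\Big[W_x\log\frac r\varphi-w_{x-1}\log\frac\lambda\varphi\Big]
=-W_x\mathcal D_x+W_x(r-\varphi)-w_{x-1}(\lambda-\varphi)+X_x,
\end{equation}
where
\[
X_x=(W_x-w_{x-1})\big[q(\lambda)+b(\lambda-r)\log(\lambda/\varphi)\big].
\]
Next, because $1-u$ vanishes on $[0,M]$,
\begin{align*}
\E[W_x(r_x-\varphi)\,|\,\F_x]&=w_x\big[\lambda_x-\varphi+\varphi z_x-\nu_x(g_x(1-u))\big]\\
&\le w_x\big[\lambda_x-\varphi-(\alpha(x)-\varphi-\omega(M))z_x+C\delta\,\bar\nu_x(M)\big].
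\end{align*}
The terms $w_x(\lambda_x-\varphi)$ telescope against the third term on the right
of \eqref{pair}. The total coefficient of $w_xz_x$ is at most
\[
-\Big(\alpha(x)-\varphi-\varphi\log\frac{\alpha(x)}\varphi\Big)+\frac{c_1}4+C\omega(M)
\le-\frac{c_1}2
\]
when $M$ is large, since $\alpha(x)\ge c$. This is the term that controls
condensates.

The pairing leaves over $-w_{n-1}J_{n-1}\log(\lambda_{n-1}/\varphi)$ and
$w_1J_1\log(\lambda_1/\varphi)$. Each is at most $Cw_x(1+r_{x+1})$ for the
corresponding $x$. For the second one, note that $\lambda_1=g_1(\eta(1))$ is
either $0$ or in $[1/A,A]$. By \eqref{cv}, $\E[w_xr_{x+1}]\le C\E w_x$, so all
boundary terms together are at most $C\mathcal B$. Setting
\[
\mathcal E=\sum_x\E\big[w_xz_x+W_x\mathcal D_x
+w_x\lambda_x\Hh_M(\hat\nu_x|\nu_x^+)\big],
\]
we have shown that
\begin{equation}\label{main}
\frac{d\mathcal Z}{dt}\le-\frac{\mathcal E}C+C\mathcal B
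+\sum_x\E\Big[X_x+\delta w_x\big(\Sigma_x+\varphi'(S(\nu_x)+\eps_0)
+C_1\bar\nu_x(M)\big)\Big],
\end{equation}
where $C_1$ does not depend on $M$ or $\delta$. We now fix $M$ so large that
Lemma \ref{lem_T} holds with this $C_1$.

\medskip
\emph{Step three: local equilibrium.} Call a family $(V_x)$ of nonnegative
variables \emph{negligible} if for every $\kappa>0$ there is a constant
$C_{M,\kappa}$, independent of $\delta$, $n$, $t$, the law and the environment,
such that
\[
\sum_x\E V_x\le\kappa\mathcal W+C_{M,\kappa}(\mathcal E+\delta\mathcal W+\mathcal B).
\]
If $(V'_x)$ is negligible, and $V_x\le\kappa w_x+C_\kappa V'_x$ for every
$\kappa>0$, then $(V_x)$ is negligible. We check that the following families are
negligible.

\begin{enumerate}
\item[(i)] $w_x-W_x$ and $|w_x-w_{x-1}|$. The first has mean $\E[w_xz_x]$, and
$|W_x-w_{x-1}|\le C_M\delta W_x$ by \eqref{ratio}.

\item[(ii)] $w_x|\lambda_{x-1}-r_x|$. We have
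$\E[(w_x-W_x)(\lambda_{x-1}+r_x)]\le2A\,\E[w_xz_x]$, and
$|\lambda_{x-1}-r_x|\le2\sqrt{A\mathcal D_x}+\mathcal D_x$.

\item[(iii)] $w_x|\lambda_{x-1}-\lambda_x|$. It is enough to treat the square.
Since $\E[r_x|\F_x]=\lambda_x$,
\begin{align*}
\E\,w_x(\lambda_{x-1}-\lambda_x)^2
={}&\E[w_{x-1}\lambda_{x-1}^2-w_x\lambda_x^2]+\E[(w_x-w_{x-1})\lambda_{x-1}^2]\\
&-2\,\E[w_x\lambda_x(\lambda_{x-1}-r_x)].
\end{align*}
The first term telescopes, and the others are covered by (i) and (ii).

\item[(iv)] $w_xe(\nu_x)$. This follows from (ii) and (iii).

\item[(v)] $w_x|\lambda_x-r_{x+1}|$. This follows from (ii), because
$w_x\le Cw_{x+1}$ by \eqref{ratio}. The term $x=n-1$ has mean at most
$C\mathcal B$.

\item[(vi)] $w_x\lambda_x\big(|S(\hat\nu_x)-S(\nu_x)|+|S(\nu_x^+)-S(\hat\nu_x)|\big)$.
As a function of the masses of the $M+1$ cells, $S$ is bounded and uniformly
continuous, uniformly in $g$. For the first difference use
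$\lambda_x\|\hat\nu_x-\nu_x\|_1=e(\nu_x)$ and (iv). For the second use Pinsker's
inequality and the last term of $\mathcal E$.
\end{enumerate}

\emph{Step four: conclusion.} By (v) and (vi), $w_x\Sigma_x$ differs from
$-w_x\lambda_x(S(\nu_x)+\eps_0)$ by a negligible family. It remains to treat
$X_x$. By \eqref{ratio},
\[
\big|W_x-w_{x-1}-\delta W_x(\zeta(\eta(x))-k_x)\big|\le C_M\delta^2W_x .
\]
The function $q$ is uniformly continuous on $[0,A]$. By (i) and (iii),
$(W_x-w_{x-1})q(\lambda_{x-1})$ therefore differs from
$\delta w_x(\zeta(\eta(x))-k_x)q(\lambda_x)$ by $\delta$ times a negligible
family.

For the second part of $X_x$, return to the notation of Step two and put
$d=|\lambda-r|\le\max(\lambda,r)$. Then
\[
|\log(\lambda/\varphi)|\le C+\log\frac{\max(\lambda,r)}\lambda+\log^+\frac\varphi d ,
\]
and so
\[
b\,|(\lambda-r)\log(\lambda/\varphi)|\le\mathcal D_x+Cd\big(1+\log^+(\varphi/d)\big)
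\le\mathcal D_x+\kappa+C_\kappa d .
\]
By (ii), this part of $X_x$ is also $\delta$ times a negligible family.

Conditioning on $\F_x$, we see that the last sum in \eqref{main} is at most
\[
\delta\sum_x\E\,w_x\big[T(\nu_x)+C_1\bar\nu_x(M)\big]+\delta\sum_x\E V_x
\]
with $(V_x)$ negligible. Apply Lemma \ref{lem_T} and (iv), and take
$\kappa=\kappa_0/2$ in the definition of negligibility. This gives
\[
\frac{d\mathcal Z}{dt}\le-\frac{\mathcal E}C+C\mathcal B
+\delta\Big[-\frac{\kappa_0}2\mathcal W
+C_M(\mathcal E+\delta\mathcal W+\mathcal B)\Big].
\]
For small $\delta$, the coefficients of $\mathcal E$ and $\mathcal W$ are
negative.\qed

\appendix
\section{Proof of Lemma \ref{lem_one}}\label{app_A}
Suppose that the statement fails for some $\kappa$. Then for each $\ell$ there
is a counterexample with $d_0=\ell^{-4}$. Let
$\Gamma=\ell^{-1}\sum_{i=1}^\ell g_{y+i}(\eta(y+i))$. Removing a particle
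changes $\Gamma$ by at most $A/\ell$, and does not change it if the particle is
at $y$. Let $F_0$ be bounded and $\chi$ Lipschitz. Apply \eqref{exch} to
$F=F_0(\eta(y))\chi(\Gamma)$ on the bonds between $y$ and $y+i$, and average
over $i$. We get
\[
E_P\big[g_y(\eta(y))F_0(\eta(y)-1)\chi(\Gamma)\big]
=E_P\big[\Gamma F_0(\eta(y))\chi(\Gamma)\big]+O(1/\ell).
\]
Along a subsequence, $g_y\to g$ in $\G$, and $(\eta(y),\Gamma)$ converges in law
on $\overline\N\times[0,A]$ to some pair $(\xi,\Psi)$. Let $\nu$ be the law of
$\xi$ given $\Psi$. The choices $F_0=1$ and $F_0=\mathbf 1_{\{j\}}$ show that
$\nu(g)=\Psi$ and $e(\nu)=0$ almost surely. By Lemma \ref{lem_zero},
$\Psi\le\Phi_g(E[\xi|\Psi])$. By concavity,
\[
\lim E_P[g_y(\eta(y))]=E\Psi\le\Phi_g(E\xi).
\]
Now let $0\le\psi<\Phi_g(E\xi)$. Then $\psi<g(\infty)$ and
$R_g(\psi)<E\xi\le\liminf E_P[\eta(y)]$. By continuity of $R$ in $g$, we have
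$\Phi_y(E_P[\eta(y)])\ge\psi$ for large $\ell$. Hence
$\liminf\Phi_y(E_P[\eta(y)])\ge\Phi_g(E\xi)$, a contradiction.\qed

\section{Proof of Lemma \ref{lem_T}}\label{app_B}
Since $q\ge0$, we may take $k=R_g(\varphi)$. We drop the index $g$. All
estimates are uniform in $g\in\G_c$.

\medskip
\emph{Step one: the equilibrium inequality.} For $\rho\ge0$ let
\[
s(\rho)=\int_k^\rho\log\frac{\Phi(y)}\varphi\,dy\ \ge0 .
\]
Differentiation shows that $s(R(\psi))$ is the entropy of $\theta_\psi$ relative
to $\theta_\varphi$, and that
\begin{equation}\label{leg}
s(\rho)=\sup_{\varphi\le\psi<\alpha}\Big\{\rho\log\frac\psi\varphi
-\log\frac{Z(\psi)}{Z(\varphi)}\Big\}\qquad(\rho\ge k).
\end{equation}
We also have $q(\Phi(\rho))=\int_k^\rho\log(\Phi/\varphi)\,\Phi'\,dy$. The
function $\log(\Phi/\varphi)$ is nondecreasing, and $\Phi'$ is nonincreasing by
\eqref{convex}. Chebyshev's integral inequality on the interval between $k$ and
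$\rho$ gives
\[
(\rho-k)\,q(\Phi(\rho))\le(\Phi(\rho)-\varphi)\,s(\rho).
\]
Consequently,
\begin{align*}
T_\infty(\rho)&:=(\rho-k)\,q(\Phi(\rho))-(\Phi(\rho)-\varphi')(s(\rho)+\eps_0)\\
&\le-\eps\,s(\rho)-\eps_0(\Phi(\rho)-\varphi+\eps).
\end{align*}
Because $\Phi$ is $A$-Lipschitz, there is $s_0>0$ such that $s(\rho)\ge s_0$
whenever $\Phi(\rho)\le\varphi-\eps/2$. Choose $\eps_0=\eps s_0/(4\varphi)$.
Considering this case and its complement separately, we get
\[
T_\infty(\rho)\le-\tfrac12\eps\,s(\rho)-\min(\eps s_0/4,\ \eps_0\eps/2).
\]
Put $\varphi_1=(\varphi+c)/2$. Taking $\psi=\varphi_1$ in \eqref{leg} shows that
$s(\rho)\ge\rho/C-C$. Hence there is $\kappa_0>0$ such that
\begin{equation}\label{Tinf}
T_\infty(\rho)\le-4\kappa_0(1+\rho)\qquad(\rho\ge0).
\end{equation}

\emph{Step two: laws with $e(\nu)=0$.} Let $\rho=\nu(\zeta)$. We write $o(1)$
for quantities that tend to $0$ as $M\to\infty$, uniformly in $g$ and in such
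$\nu$.

If $\lambda\le\varphi_1$, then $\nu=\theta_\lambda$ by Lemma \ref{lem_zero}, and
these laws have uniformly exponential tails. So $\rho=R(\lambda)+o(1)$, and
\eqref{tail} gives $S(\nu)=s(R(\lambda))+o(1)$. Thus
$T(\nu)=T_\infty(R(\lambda))+o(1)$.

Now let $\lambda>\varphi_1$. By Lemma \ref{lem_zero}, $\Phi(\rho)\le\lambda$,
and $\nu$ dominates $\theta_{\lambda-\iota}$ for every small $\iota>0$. For
fixed $\iota$ the latter laws have uniformly exponential tails, so
$\rho\ge R(\lambda-\iota)-o(1)$. It follows that $\Phi(\rho)=\lambda+o(1)$, and
that $\rho\ge k$ for large $M$. The function $\zeta$ is constant on the cells of
level $M$, and $\zeta(j)\le j$. So for $\varphi\le\psi<\alpha$ the entropy
inequality gives
\[
S(\nu)\ge\rho\log\frac\psi\varphi-\log\theta\big((\psi/\varphi)^\zeta\big)
\ge\rho\log\frac\psi\varphi-\log\frac{Z(\psi)}{Z(\varphi)} .
\]
By \eqref{leg}, $S(\nu)\ge s(\rho)$. Since $\lambda>\varphi'$ and
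$s(\rho)\le C(1+\rho)$, we conclude that
$T(\nu)\le T_\infty(\rho)+o(1)(1+\rho)$.

In both cases \eqref{Tinf} gives $T(\nu)\le-3\kappa_0(1+\rho)$ for large $M$.
Also $\bar\nu(M)\le\rho/(M-1)$. Therefore, for large $M$,
\begin{equation}\label{zero}
e(\nu)=0\quad\Longrightarrow\quad T(\nu)+C_1\bar\nu(M)\le-2\kappa_0 .
\end{equation}

\emph{Step three: compactness.} Fix such an $M$. The set of pairs $(g,\nu)$,
with $g\in\G_c$ and $\nu$ a law on $\overline\N$, is compact. On this set
$T(\nu)+C_1\bar\nu(M)$ is continuous, hence bounded, and $e(\nu)$ is lower
semicontinuous. By \eqref{zero}, $e$ does not vanish on the compact subset where
$T(\nu)+C_1\bar\nu(M)\ge-\kappa_0$. It is therefore bounded below there by a
positive constant, and the lemma follows.\qed

\end{document}
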